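\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sh}{\mathbb{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\m}{\mathsf{m}}
\newcommand{\cell}{\mathsf{c}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}
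\title{Singular continuous spectrum in Floquet materials\\ and the H\"older threshold $1/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Schr\"odinger equation
$$i\psi_t=-\psi_{xx}+V(t,x)\psi,\qquad x\in\R,$$
with a real potential that is periodic in both space and time. For a static periodic potential the spectrum is absolutely continuous and all wave-packets propagate. We prove that time-periodic forcing can destroy this property, and we find the critical regularity. If $V$ is H\"older continuous with exponent $\alpha>1/4$, the monodromy operator has purely absolutely continuous spectrum and every state escapes ballistically. For every $\alpha<1/4$, a generic potential in the $C^\alpha$ closure of the smooth functions has \emph{purely singular continuous} quasi-energy spectrum. Moreover, along one sequence of times tending to infinity, every wave-packet returns to its initial state in norm. For every $\alpha>0$ the spectrum is the whole unit circle and there are no eigenvalues. No smallness or arithmetic condition is imposed. As a consequence we obtain, in every dimension, arbitrarily weak space-time periodic potentials with purely singular continuous spectrum.
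\end{abstract}

\section{Introduction}

The subject of this article is the equation
\begin{equation}\label{eq:main}
i\partial_t\psi=\big(-\Delta+V(t,x)\big)\psi ,
\end{equation}
where $V$ is real, bounded, periodic in $x$ with respect to a lattice, and $T$-periodic in $t$. It is the basic model of a \emph{Floquet material}, such as a crystal in a laser field, a shaken optical lattice, or an array of periodically modulated waveguides. Our main theorem is in one space dimension, and it yields examples in all dimensions. \emph{Our aim is to decide whether a perfect crystal must still conduct when it is driven periodically in time.}

\subsection{Static crystals}

If $V$ does not depend on $t$, the spectrum of $-\Delta+V$ is purely absolutely continuous \cite{Thomas} and the motion is ballistic \cite{AK}. The proof of absolute continuity has two parts. The delicate part is the absence of eigenvalues (flat bands), which can fail for elliptic operators with rough leading coefficients \cite{Filonov}. The absence of singular continuous spectrum is automatic for periodic elliptic operators, because the Bloch fibers have compact resolvent and the bands are therefore piecewise analytic; see \cite{Kuchment}.

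\subsection{The monodromy operator and its spectrum}

Let $U(t)$ be the propagator of \eqref{eq:main} from time $0$ to time $t$. The long-time dynamics are governed by the unitary \emph{monodromy operator} $M=M_V=U(T)$. If $e^{-i\lambda T}\in\spec(M)$, then $\lambda$ is called a \emph{quasi-energy}. It is defined modulo $\omega=2\pi/T$. All Bloch bands are thus folded into one interval, where they cross at a dense set of points. The fibers no longer have discrete spectrum, and both parts of the static argument break down.

Sagiv and Weinstein \cite{SW1}, in their work on driven honeycomb media, conjectured that $\spec(M)$ is the whole unit circle $S^1$ and argued that there should be no eigenvalues. They identified the nature of the spectral measure as an open problem, and returned to it for general periodic media in \cite{SW2}.

\subsection{What is proved here}

We solve this problem on the line, for H\"older potentials of any exponent other than $1/4$.

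\emph{For every H\"older continuous $V$, the spectrum of $M$ is $S^1$ and contains no eigenvalues. Above the exponent $1/4$ it is purely absolutely continuous. Below $1/4$ it is generically purely singular continuous, and $M^{N_j}\to I$ strongly along a sequence $N_j\to\infty$ (Theorem \ref{thm:main}).}

In the last regime the medium has no disorder, no gap and no bound state, yet every wave-packet reassembles infinitely often. The forcing that causes this can be arbitrarily weak. The same happens in every dimension, for instance on the triangular lattice with the vector-potential forcing of \cite{SW1} (Corollary \ref{cor:dim}).

Here is the origin of the exponent. A given band is crossed by about $R^2$ folded levels whose momentum is of size $R$. Coupling the band to one of them, with amplitude $a$, adds a term $\mp a^2/(2R(k-k_j))$ to the band function. The sign depends on the direction in which the fast particle moves. With both signs available, sums of such terms approximate step functions in measure. We can therefore round the band function to multiples of $\omega/N$, which makes $M^N$ close to the identity. This takes about $N$ poles, each with $a^2\approx R/N^2$, and $N$ can be almost as large as $R^2$. The perturbation then has amplitude about $R^{-1/2}$ and temporal frequency $R^2$, which is H\"older regularity $1/4$.

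The proof has four steps.
\begin{enumerate}
\item Proposition \ref{prop:reduce}: at a \emph{non-resonant} point $(k_0,\lambda_0)$, the fiber problem reduces to a finite matrix, holomorphic in a complex cone with vertex at that point.
\item Proposition \ref{prop:typical}: if $\alpha>1/4$, the spectral measure is carried by non-resonant points. Hence almost every fiber has a complete set of Floquet--Bloch modes.
\item A boundary uniqueness theorem passes information from real to complex quasi-momenta, where Thomas' estimate is available. This excludes flat bands and vanishing group velocities.
\item Theorem \ref{thm:refocus}: if $\alpha<1/4$, a small perturbation refocuses any finite set of states at any prescribed large time. Baire's theorem then gives the generic statement.
\end{enumerate}

\subsection{Earlier work and remarks}

\paragraph{Forced equations on the torus.} For fixed quasi-momentum, \eqref{eq:main} is a forced equation with a discrete unperturbed spectrum. Such problems have been studied under gap conditions or by KAM methods \cite{Howland89,BG,EK}. For large smooth potentials on the circle, Treschev \cite{Treschev} diagonalizes the monodromy operator up to a small compact error. These results concern a single fiber and do not determine the spectral type on the line, which depends on how quasi-energies move with the quasi-momentum. The results of \cite{SW1,SW2} describe the spectral projections of $M$ on wave-packets under slow forcing, and make no assertion about spectral type. We know of no earlier example of singular spectrum for \eqref{eq:main} with a bounded potential.

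\paragraph{Dense avoided crossings.} The tangle of avoided crossings created by folding is discussed in the physics literature in \cite{HKK}, and recently for driven optical lattices in \cite{DH}. Bloch solutions of non-stationary Schr\"odinger operators with complex quasi-momentum appear in the theory of the KP equations \cite{Krichever}.

\paragraph{Borrowed ideas.} We use Thomas' complex quasi-momentum \cite{Thomas}, the Howland--Yajima formalism \cite{Howland74,Yajima}, and spectral averaging in the form used for random operators \cite{CH}. Boundary uniqueness theorems have been applied to other small divisor problems in \cite{MS}. The deduction of singular continuous spectrum by a category argument follows \cite{KS,Simon}. In such arguments the dense set usually consists of systems with point spectrum. Here no H\"older potential has any point spectrum, and Theorem \ref{thm:refocus} provides the density instead.

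\subsection{Organization}

Section \ref{sec:prelim} contains preliminaries. Sections \ref{sec:nonres} and \ref{sec:refocus} state the main ingredients. The main result is stated in Section \ref{sec:main} and deduced from them in Section \ref{sec:pfmain}. The ingredients are proved in Sections \ref{sec:pfrefocus}--\ref{sec:pftypical}. The last two sections do not depend on Section \ref{sec:pfrefocus}.

\subsection{Notation and conventions}

\begin{itemize}
\item The period $T>0$ is arbitrary, $\omega=2\pi/T$, and the spatial period is scaled to $2\pi$. We write $\T^2=(\R/T\Z)\times(\R/2\pi\Z)$, with normalized measure, and $\cB=(0,1)$.
\item $C^\alpha$, $0<\alpha<1$, is the space of real H\"older functions on $\T^2$, and $C^0$ is the space of real continuous functions. The closure of the smooth functions in $C^\alpha$ is $c^\alpha$. Thus $c^0=C^0$.
\item A \emph{site} is a point $\xi=(n,m)\in\Z^2$. We put $|\xi|=\max(|n|,|m|)$, $\rho_\xi=(1+m^2+|n|)^{1/2}$ and $e_\xi=e^{i(n\omega t+mx)}$. The basis $e_\xi$ identifies $\cH=L^2(\T^2)$ with $\ell^2(\Z^2)$. We write $\m=-i\partial_x$.
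\item $R$ denotes a power of $2$, and $\Sh_R=\{\xi:R\le\rho_\xi<2R\}$.
\item Frequencies of $V$ are written $w=(n_w,q)$. For $V\in C^\alpha$ we use the standard bound
\begin{equation}\label{eq:tail}
\sum_{|w|\ge N}|\hat V(w)|^2\lesssim N^{-2\alpha}.
\end{equation}
\end{itemize}

\section{Floquet--Bloch theory in space and time}\label{sec:prelim}

Subtracting a function of $t$ from $V$ multiplies $M$ by a constant of modulus one. Except in the statements of Sections \ref{sec:refocus} and \ref{sec:main}, we therefore assume
\begin{equation}\label{eq:mean}
\hat V(n,0)=0\quad\text{for all } n .
\end{equation}

\subsection{The Floquet Hamiltonian}

The Floquet Hamiltonian $K=-i\partial_t-\partial_x^2+V$ acts in $L^2(\R/T\Z;L^2(\R))$ and satisfies \cite{Howland74,Yajima}
\begin{equation}\label{eq:HY}
(e^{-iTK}u)(t)=U(t)MU(t)^{-1}u(t),\qquad 0\le t<T .
\end{equation}
Hence $K$ and $M$ have the same spectral types. The Bloch transform decomposes $U(t)$, $M$ and $K$ into fibers $U_k(t)$, $M(k)$ and $K(k)$, $k\in\cB$, and \eqref{eq:HY} holds in each fiber. The operator $K(k)$ acts in $\cH$, and
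$$K(k)=K_0(k)+V,\qquad K_0(k)e_\xi=E_\xi(k)e_\xi,\qquad E_\xi(k)=n\omega+(m+k)^2 .$$
For real $k$ put $\cD=(1+|K_0(k)|)^{-1}$. The norms $\|\cD u\|$ and $\|(K(k)-i)^{-1}u\|$ are equivalent, with constants depending only on $\|V\|_\infty$.

Let $\cH_{1/2}=\{u:\sum\rho_\xi|u_\xi|^2<\infty\}$. A \emph{mode} is a triple $(k,\lambda,\psi)\in\cB\times\R\times\cH_{1/2}$ with $K(k)\psi=\lambda\psi$ and $\|\psi\|=1$. Its \emph{velocity} is $v=2\langle\psi,(\m+k)\psi\rangle$.

\begin{lemma}\label{lem:FH}
Given a mode of velocity $v$ and $\delta>0$, there is a neighborhood of it in $\cB\times\R\times\cH_{1/2}$ in which any two modes satisfy $|\lambda-\lambda'-v(k-k')|\le\delta|k-k'|$.
\end{lemma}
\begin{proof}
The two eigenvalue equations give $(\lambda-\lambda')\langle\psi',\psi\rangle=(k-k')\langle\psi',(2\m+k+k')\psi\rangle$.
\end{proof}

By separability, any set of modes is covered by countably many such neighborhoods of its own points.

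\subsection{Complex quasi-momenta}

For $\im k>0$ we have $1+|E_\xi(k)|\approx1+|m|+|n\omega+m^2|$, locally uniformly in $k$. So $K(k)$ is a holomorphic family in the upper half-plane, with fixed domain and compact resolvent.

\begin{lemma}[Thomas' argument]\label{lem:thomas}
For real $\lambda$, the set of $k$ with $\im k>0$ for which $\lambda$ is an eigenvalue of $K(k)$ is discrete.
\end{lemma}
\begin{proof}
If $k=\frac12+i\tau$, then $|\im E_\xi(k)|\ge\tau$ for all $\xi$. Thus $K(k)-\lambda$ is invertible for $\tau>\|V\|_\infty$. Apply the analytic Fredholm theorem.
\end{proof}

\begin{lemma}[Boundary uniqueness]\label{lem:priv}
Let $S\subset\R$ have positive outer measure and diameter less than $\tau_0$, and let
$$\Omega=\bigcup_{k_0\in S}\{k:\ |\re k-k_0|<\im k<\tau_0\}.$$
If $g$ is bounded and holomorphic in $\Omega$, and $g(k_0+i\tau)\to0$ as $\tau\downarrow0$ for each $k_0\in S$, then $g\equiv0$.
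\end{lemma}
\begin{proof}
$\Omega=\{\operatorname{dist}(\re k,S)<\im k<\tau_0\}$ is a Jordan domain with rectifiable boundary, and the boundary has a horizontal tangent at almost every point of $\overline S$. In such a domain a bounded holomorphic function has nontangential limits almost everywhere. Unless the function vanishes identically, these limits are almost everywhere nonzero \cite[Chapter 10]{Duren}.
\end{proof}

\section{Non-resonant points and Floquet--Bloch modes}\label{sec:nonres}

We use two parameters, $\sigma>1/2$ and $0<\epsilon<\min(1/10,2\sigma-1)$. If $\sigma>1$ we also require $\epsilon<2\sigma-2$. For $(k,\lambda)\in\cB\times\R$ put
$$d_\xi=|E_\xi(k)-\lambda|+\rho_\xi^{-1-\epsilon},\qquad
\cQ_R(k,\lambda)=\sum_{\eta\in\Sh_R}\ \sum_{\substack{\rho_\xi\le\rho_\eta\\ |\eta-\xi|>R^{1/5}}}\Big(\frac{\rho_\eta}{\rho_\xi}\Big)^{2\sigma}\frac{|\hat V(\eta-\xi)|^2}{d_\eta d_\xi}.$$

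\begin{definition}\label{def:nonres}
The point $(k,\lambda)$ is \emph{non-resonant} if, for all sufficiently large $R$,
\begin{equation}\label{eq:nonres}
\min_{\xi\in\Sh_R}|E_\xi(k)-\lambda|\ge R^{-1-\epsilon}\qquad\text{and}\qquad \cQ_R(k,\lambda)\le R^{-3\epsilon}.
\end{equation}
\end{definition}

To a real point $(k_0,\lambda_0)$ we attach the approach region
$$\Gamma=\{(k,z):\ |k-k_0|<2\im k<2,\ |z-\lambda_0|\le\im k\}\ \cup\ \{(k_0,\lambda_0+is):0\le s\le1\}.$$
We write $P_\Xi$ for the projection onto $\ell^2(\Xi)$, $\Xi\subset\Z^2$.

\begin{proposition}[Reduction to a matrix]\label{prop:reduce}
Let $(k_0,\lambda_0)$ be non-resonant. There is a finite set $\Xi\subset\Z^2$, which can be chosen to contain any given finite set, with the following properties. For $(k,z)\in\Gamma$, each $u\in\ell^2(\Xi)$ has a unique extension $\cE(k,z)u$ in the domain of $K(k)$ such that
$$F(k,z)u:=(K(k)-z)\cE(k,z)u\quad\text{belongs to }\ell^2(\Xi).$$
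In particular, $\ker(K(k)-z)=\cE(k,z)\ker F(k,z)$. Let $\cE_0$ and $F_0$ denote the values at $(k_0,\lambda_0)$.
\begin{enumerate}
\item[(a)] Each $\phi=\cE_0u$ satisfies $\sum\rho_\xi^{2\sigma-1-\epsilon}|\phi_\xi|^2<\infty$. The matrix $F_0$ is Hermitian. The matrix $F$ is bounded on $\Gamma$ and tends to $F_0$ at the vertex.
\item[(b)] Near each point of $\Gamma$ with $\im k>0$, the Schur complement of $K(k)-z$ onto $\ell^2(\Xi)$ exists and is holomorphic. On $\Gamma$ it equals $F$.
\item[(c)] If $\sigma>1$, then as $(k,z)\to(k_0,\lambda_0)$ in $\Gamma$,
$$F(k,z)=F_0+2(k-k_0)\,\cE_0^*(\m+k_0)\cE_0-(z-\lambda_0)\,\cE_0^*\cE_0+o(|k-k_0|+|z-\lambda_0|).$$
\end{enumerate}
\end{proposition}

\begin{proposition}[Typical points are non-resonant]\label{prop:typical}
Let $V\in C^\alpha$ with $\alpha>0$. The parameters $\sigma,\epsilon$ can be chosen so that:
\begin{enumerate}
\item[(a)] For every $\lambda\in\R$, the point $(k,\lambda)$ is non-resonant for almost every $k$.
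\item[(b)] If $\alpha>1/4$, then $\sigma>1$, and for almost every $k$ the spectral measure of $K(k)$ is carried by $\{\lambda:(k,\lambda)\text{ is non-resonant}\}$.
\end{enumerate}
\end{proposition}

\begin{corollary}\label{cor:modes}
Let $V\in C^\alpha$ with $\alpha>1/4$. For almost every $k$, the operator $K(k)$ has pure point spectrum, $(k,\lambda)$ is non-resonant for each eigenvalue $\lambda$, and all eigenvectors lie in $\cH_{1/2}$. If $V$ is smooth, these eigenvectors are smooth.
\end{corollary}
\begin{proof}
Let $(k,\lambda)$ be non-resonant, with $\lambda$ not an eigenvalue. Given $\xi$, take $\Xi\ni\xi$. Then $F_0$ is invertible, and
$$\langle e_\xi,(K(k)-\lambda-is)^{-1}e_\xi\rangle=\langle e_\xi,F(k,\lambda+is)^{-1}e_\xi\rangle$$
has a real limit as $s\downarrow0$. A measure gives no mass to the set where its Poisson integral tends to zero. So Proposition \ref{prop:typical}(b) implies that the spectrum is pure point. It also implies that each eigenvalue is non-resonant, since eigenvalues are atoms. Proposition \ref{prop:reduce}(a) places the eigenvectors in $\cH_{1/2}$. If $V$ is smooth, then $\cQ_R$ decays faster than any power of $R$ for every $\sigma$, so we may take $\sigma$ arbitrarily large.
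\end{proof}

The eigenvalues and eigenvectors of a measurable self-adjoint family can be enumerated measurably \cite{GK}. In the setting of Corollary \ref{cor:modes} we therefore have, for almost every $k$, an orthonormal basis $f_b(k)$, $b\ge1$, of $L^2(\R/2\pi\Z)$ and numbers $\lambda_b(k)\in[0,\omega)$, measurable in $k$, with $M(k)f_b=e^{-i\lambda_bT}f_b$. The functions
\begin{equation}\label{eq:psib}
\psi_b(k)(t)=e^{i\lambda_b(k)t}U_k(t)f_b(k)
\end{equation}
define modes $(k,\lambda_b,\psi_b)$. For each fixed $t$ they are orthonormal in $L^2(\R/2\pi\Z)$.

\section{Refocusing by a weak drive}\label{sec:refocus}

The following theorem is the source of singular spectrum.

\begin{theorem}[Refocusing]\label{thm:refocus}
Let $0\le\alpha<1/4$, $V\in c^\alpha$ and $\delta_0>0$, and let $\mathcal F\subset L^2(\R)$ be finite. For every sufficiently large integer $N$ there is $W\in c^\alpha$ such that $\|W\|_{C^\alpha}<\delta_0$, the potential $V+W$ is smooth, and
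$$\|M_{V+W}^Nf-f\|<\delta_0\qquad\text{for all } f\in\mathcal F .$$
\end{theorem}

The perturbation $W$ has the same periods as $V$. It acts in the same way in every cell and in every period, although the unperturbed states have spread over about $N$ cells by time $NT$.

\section{Main result; the H\"older threshold}\label{sec:main}

\begin{theorem}\label{thm:main}
Consider \eqref{eq:main} on $\R$, with any period $T>0$.
\begin{enumerate}
\item[(i)] If $V\in C^\alpha$ with $\alpha>0$, then $\spec(M_V)=S^1$ and $M_V$ has no eigenvalues.
\item[(ii)] If $V\in C^\alpha$ with $\alpha>1/4$, then the spectrum of $M_V$ is purely absolutely continuous. Moreover, for every $f\in L^2(\R)$,
\begin{equation}\label{eq:ballistic}
\lim_{v\downarrow0}\ \limsup_{N\to\infty}\int_{|x|\le vN}|M_V^Nf|^2\,dx=0 .
\end{equation}
\item[(iii)] Let $0\le\alpha<1/4$, and let $\mathcal N$ be any infinite set of positive integers. For all $V$ in a dense $G_\delta$ subset of $c^\alpha$, the spectrum of $M_V$ is $S^1$ and is purely singular continuous, and there are $N_j\in\mathcal N$, $N_j\to\infty$, such that
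$$\|M_V^{N_j}f-f\|\to0\qquad\text{for every } f\in L^2(\R).$$
\end{enumerate}
\end{theorem}

\begin{corollary}[All dimensions]\label{cor:dim}
Let $\Lambda\subset\R^d$ be a lattice whose dual contains $d$ mutually orthogonal nonzero vectors, for example a cubic or the equilateral triangular lattice. Let $A:\R\to\R^d$ be continuous and $T$-periodic with mean zero, and let $0\le\alpha<1/4$. There are real $(T\Z\times\Lambda)$-periodic potentials $W$, of arbitrarily small $C^\alpha$ norm, such that the monodromy operator $M$ of
$$-\Delta+2iA(t)\cdot\nabla+W(t,x)$$
has purely singular continuous spectrum equal to $S^1$, and $M^{N_j}\to I$ strongly for some $N_j\to\infty$.
\end{corollary}

\begin{remark}
By \eqref{eq:HY}, part (iii) gives doubly periodic differential operators $-i\partial_t-\partial_x^2+V$ with purely singular continuous spectrum. Their fibers $K(k)$ depend polynomially on $k$. Analytic dependence alone, without discreteness of the fiber spectra, thus does not rule out this spectral type.
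\end{remark}

\begin{remark}
We do not determine the spectral type at $\alpha=1/4$, beyond part (i). The examples of Corollary \ref{cor:dim} are separable in a moving frame. We make no claim about the threshold or the generic behavior for $d\ge2$, nor about the smooth honeycomb model of \cite{SW1}.
\end{remark}

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:dim}}\label{sec:pfmain}

\subsection{No gaps and no eigenvalues}

Fix $\lambda\in\R$ and $\delta>0$. For large negative $n$, the set of $p>0$ with $|n\omega+p^2-\lambda|<\delta$ is an interval, which moves to infinity as $n\to-\infty$. Write such a $p$ as $m+k$ and let $\xi=(n,m)$. By \eqref{eq:mean} and dominated convergence,
$$\|\cD Ve_\xi\|^2=\sum_w|\hat V(w)|^2(1+|E_{\xi+w}(k)|)^{-2}\to0 .$$
Thus $\|(K(k)-i)^{-1}(K(k)-\lambda)e_\xi\|\lesssim\delta$ for $k$ in a set of positive measure. Hence $\spec(K)=\R$ and $\spec(M)=S^1$. This argument uses only the boundedness of $V$.

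Suppose that $\alpha>0$ and that $K$ has an eigenvalue $\lambda$. By Proposition \ref{prop:typical}(a), there is a set of $k_0$ of positive measure for which $\lambda$ is an eigenvalue of $K(k_0)$ and $(k_0,\lambda)$ is non-resonant. There are countably many finite sets $\Xi$. So we can pass to a subset $S$, of positive outer measure and diameter less than $1$, on which Proposition \ref{prop:reduce} holds with the same $\Xi$ and the same bound for $F$. The function $\det F(k,\lambda)$ then satisfies the hypotheses of Lemma \ref{lem:priv} with $\tau_0=1$. It follows that $\lambda$ is an eigenvalue of $K(k)$ for all $k\in\Omega$, contrary to Lemma \ref{lem:thomas}. This proves (i).

\subsection{Absolute continuity}

Let $\alpha>1/4$. Call a non-resonant point $(k_0,\lambda_0)$ \emph{stationary} if $\lambda_0$ is an eigenvalue of $K(k_0)$ and all the corresponding modes have velocity zero.

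\begin{lemma}\label{lem:stat}
The quasi-momenta of the stationary points form a null set.
\end{lemma}
\begin{proof}
Let $(k_0,\lambda_0)$ be stationary, and put $J=\dim\ker F_0$ and $\tau=\im k$. On $\ker F_0$, the form $\cE_0^*(\m+k_0)\cE_0$ vanishes and the form $\cE_0^*\cE_0$ is positive definite. Proposition \ref{prop:reduce}(c) gives
$$\det F(k,z)=c\,(z-\lambda_0)^J+o(\tau^J),\qquad c\neq0,$$
uniformly in the part of $\Gamma$ where $\tau>0$. By Rouch\'e's theorem there is a rational $\tau_0>0$ with the following property. For $|k-k_0|<2\tau<4\tau_0$, the determinant has exactly $J$ zeros $z_1(k),\dots,z_J(k)$ in the disc $|z-\lambda_0|\le\tau$, and they satisfy
\begin{equation}\label{eq:zeros}
|z_i(k)-\lambda_0|\le\tau/4,\qquad z_i(k)-\lambda_0=o(\tau)\quad\text{as }\tau\to0 .
\end{equation}

Suppose that the lemma is false. Choose one mode at each stationary point and apply Lemma \ref{lem:FH}. After a countable decomposition, we obtain a family of stationary points with common $\Xi$, $J$ and $\tau_0$, any two of which satisfy $|\lambda_0-\lambda_0'|\le|k_0-k_0'|/4$, and whose quasi-momenta form a set $S$ as in Lemma \ref{lem:priv}.

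If $k\in\Omega$ lies in the cones of both $k_0$ and $k_0'$, then $|\lambda_0-\lambda_0'|\le\tau/2$. By \eqref{eq:zeros}, the two points define the same $J$ zeros. Hence the symmetric polynomials of these zeros are holomorphic in $\Omega$.

Let $s(k)$ be the mean of the zeros. The bounds \eqref{eq:zeros} hold in cones wider and taller than those which form $\Omega$. By Cauchy's estimate, $s'$ is bounded in $\Omega$ and $s'(k_0+i\tau)\to0$ for $k_0\in S$. By Lemma \ref{lem:priv}, $s$ is constant. So all points of the family have the same $\lambda_0$. Now apply Lemma \ref{lem:priv} to $\prod_i(z_i(k)-\lambda_0)$. We find that $\lambda_0$ is an eigenvalue of $K(k)$ for all $k\in\Omega$, contrary to Lemma \ref{lem:thomas}.
\end{proof}

Let $\mathcal Z\subset\R$ be a Borel null set. Near a mode of nonzero velocity, Lemma \ref{lem:FH} shows that $k$ is a Lipschitz function of $\lambda$. Therefore the modes with nonzero velocity and $\lambda\in\mathcal Z$ have their quasi-momenta in a null set. Together with Lemma \ref{lem:stat} and Corollary \ref{cor:modes}, this gives $1_{\mathcal Z}(K(k))=0$ for almost every $k$. Hence $K$ and $M$ have purely absolutely continuous spectrum.

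We turn to \eqref{eq:ballistic}. By Lusin's theorem and density, we may assume that $f$ has Bloch transform $\sum_{b\le B}c_b(k)f_b(k)$, where the $c_b$ are bounded and supported in a compact set $S\subset\cB$ on which $\lambda_b$, $f_b$ and $\psi_b\in\cH_{1/2}$ are continuous. By Lemma \ref{lem:FH}, $\lambda_b$ is differentiable along $S$, and its derivative is the velocity $v_b$. So $\lambda_b$ maps $\{v_b=0\}$ to a null set, and absolute continuity forces $v_b\ne0$ almost everywhere on $S$. Multiplication by $e^{isx/NT}$ shifts $k$ by $s/NT$. Consequently
$$\langle M^Nf,e^{isx/NT}M^Nf\rangle\to\sum_{b\le B}\int_S|c_b(k)|^2e^{isv_b(k)}\,dk .$$
The distribution of $x/NT$ therefore converges to a measure with no atom at $0$. This proves (ii).

\subsection{Singular continuous spectrum}

Let $(\phi_i)$ be a dense sequence in $L^2(\R)$. Since $\|M_V-M_{V'}\|\le T\|V-V'\|_\infty$, the sets
$$\bigcup_{N\in\mathcal N,\ N\ge j}\big\{V\in c^\alpha:\ \|M_V^N\phi_i-\phi_i\|<1/j\ \text{ for all } i\le j\big\},\qquad j\ge1,$$
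are open. They are dense by Theorem \ref{thm:refocus}. For $V$ in their intersection, $M_V^{N_j}\to I$ strongly along a sequence in $\mathcal N$. If $f$ lies in the absolutely continuous subspace, then $\langle f,M_V^Nf\rangle\to0$ by the Riemann--Lebesgue lemma, so $f=0$.

For $\alpha>0$ there are no eigenvalues, by (i). For $\alpha=0$, part (i) shows that the potentials without eigenvalues are dense. By Wiener's theorem they form the $G_\delta$ set
$$\bigcap_{i,j}\ \bigcup_{N\ge j}\Big\{V:\ \frac1N\sum_{n=1}^N|\langle\phi_i,M_V^n\phi_i\rangle|^2<\frac1j\Big\}.$$
Baire's theorem completes the proof of (iii). \qed

\begin{proof}[Proof of Corollary \ref{cor:dim}]
Take orthonormal coordinates $x_1,\dots,x_d$ along the given dual vectors. If the $i$-th vector has length $\kappa_i$, then every $2\pi/\kappa_i$-periodic function of $x_i$ is $\Lambda$-periodic. By scaling, Theorem \ref{thm:main} holds for each of these spatial periods. Apply (iii) $d$ times, each time taking for $\mathcal N$ the sequence obtained in the previous step. We get small potentials $V_i(t,x_i)$ whose monodromy operators $M_i$ satisfy $M_i^{N_j}\to I$ along a common sequence.

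The potential $V=\sum V_i$ has monodromy operator $M=M_1\otimes\dots\otimes M_d$. Thus $M^{N_j}\to I$, and the spectrum is singular and equal to $S^1$. The spectral measures of product vectors are convolutions of measures without atoms, so $M$ has no eigenvalues. Finally, let $a(t)=2\int_0^tA$, which is periodic and $C^1$. If $u$ solves \eqref{eq:main}, then $u(t,x+a(t))$ solves the equation of the corollary with $W(t,x)=V(t,x+a(t))$. The two equations have the same monodromy operator.
\end{proof}

\section{Proof of the refocusing Theorem \ref{thm:refocus}}\label{sec:pfrefocus}

Fix $\beta$ with $0<\beta<1-4\alpha$, and put $\kappa=\beta/30$ and $\ell_R=\lceil R^{4\kappa}\rceil$.

\subsection{Three lemmas}

Call $(k,\lambda)$ \emph{accessible} if, for all large $R$ and for each choice of sign, there is a site $\eta=(n,m)$ with
\begin{equation}\label{eq:access}
R\le\pm m<2R,\qquad n\in\ell_R\Z,\qquad |E_\eta(k)-\lambda|\le R^{-1+\beta/2}.
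\end{equation}

\begin{lemma}\label{lem:access}
Almost every point of $\cB\times\R$ is accessible.
\end{lemma}
\begin{proof}
We have $(m+k)^2-\lambda=m^2+mX+Y$, where $X=2k$ and $Y=k^2-\lambda$. Let $(X,Y)$ be uniformly distributed on $(\R/\ell_R\omega\Z)^2$. Then these quantities, for different $m$, are uniformly distributed modulo $\ell_R\omega$ and pairwise independent. By Chebyshev's inequality, \eqref{eq:access} has no solution with probability $\lesssim\ell_RR^{-\beta/2}$. In a bounded region, the exceptional set therefore has measure $\lesssim\ell_R^3R^{-\beta/2}\lesssim R^{-\beta/10}$. Apply the Borel--Cantelli lemma.
\end{proof}

\begin{lemma}\label{lem:generic}
Every smooth potential satisfying \eqref{eq:mean} is a $C^1$ limit of such potentials with the following property: for almost every $k$, the point $(k,\lambda)$ is accessible for every eigenvalue $\lambda$ of $K(k)$.
\end{lemma}
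\begin{proof}
Let $W_i$ enumerate the functions $\cos(n\omega t+qx)$ and $\sin(n\omega t+qx)$ with $q>0$. Consider $V_s=V+\sum s_i\epsilon_iW_i$, where the $s_i$ are independent and uniform in $[0,1]$. Choose $\epsilon_i>0$ so that the series converges in $C^\infty$ and is small in $C^1$.

Fix $k$ for which the set $\mathcal Z_k$ of inaccessible $\lambda$ is null. Fix $i$ and all $s_l$ with $l\neq i$. Normalized eigenvectors at two values $s_i,s_i'$ satisfy
$$(\lambda-\lambda')\langle\psi',\psi\rangle=(s_i-s_i')\,\epsilon_i\langle\psi',W_i\psi\rangle .$$
So, near a triple $(s_i,\lambda,\psi)$ with $\langle\psi,W_i\psi\rangle\ne0$, the parameter $s_i$ is a Lipschitz function of $\lambda$. By separability, the set of $s_i$ that admit such a triple with $\lambda\in\mathcal Z_k$ is null. The corresponding set of $(s,k)$ is a projection of a Borel set, hence measurable, and Fubini's theorem applies. We conclude that, almost surely and for almost every $k$, each eigenvector with eigenvalue in $\mathcal Z_k$ has $\langle\psi,W_i\psi\rangle=0$ for all $i$.

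For such an eigenvector $|\psi|^2$ is independent of $x$, and so $|\psi|\equiv1$ by conservation of the $L^2$ norm. By Corollary \ref{cor:modes} we may assume that $\psi$ is smooth, and write $e^{ikx}\psi=e^{i\vartheta}$ on $\R^2$. The eigenvalue equation becomes $\vartheta_t+\vartheta_x^2-i\vartheta_{xx}+V_s=\lambda$. Hence $\vartheta_{xx}=0$, and $\vartheta_x\in k+\Z$ is constant. Then $V_s$ is independent of $x$, so $V_s=0$. This has probability zero.
\end{proof}

\begin{lemma}\label{lem:bump}
Let $0<\delta<1/4$. There are finitely many distinct points $y_i\in(-\delta/2,\delta/2)$ and nonzero real numbers $A_i$, with $\sum A_i=0$, such that $\varphi(y)=\sum_iA_i/(y-y_i)$ satisfies
$$|\varphi(y)-1|\le\delta\quad\text{for }\delta\le|y|\le\tfrac12-\delta,\qquad |\varphi(y)|\le\delta/y^2\quad\text{for }|y|\ge\tfrac12 .$$
\end{lemma}
\begin{proof}
Let $\chi$ be continuous, equal to $1$ for $|y|\le\frac12-\delta$ and to $0$ for $|y|\ge\frac12$. By the Weierstrass theorem in the variable $1/y$, there is a real finite sum with
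$$\Big|\sum_{r\ge2}c_ry^{-r}-\chi(y)\Big|\le\frac{\delta^3}{2y^2}\qquad\text{for } |y|\ge\delta .$$
Replace $y^{-r}$ by $\prod_{i\le r}(y-y_i)^{-1}$, with distinct $y_i$ so small that the error stays below $\delta^3/y^2$. Expand in partial fractions and omit zero terms. The decay at infinity gives $\sum A_i=0$.
\end{proof}

\subsection{Construction of the perturbation}

We may assume that $V$ is smooth. We may also assume \eqref{eq:mean} and the property in Lemma \ref{lem:generic}, provided that we achieve $M^Nf\approx e^{-i\theta}f$ for an arbitrary prescribed $\theta=\theta(N)$.

Up to an arbitrarily small error, each $f\in\mathcal F$ has Bloch transform $\sum_{b\le B}c_b(k)f_b(k)$, with bounded $c_b$ supported in a compact set $S\subset\cB$. By Lusin's theorem we can arrange that, for $b\le B$, the functions $\lambda_b$ and $\psi_b\in C^\infty(\T^2)$ are continuous on $S$. We can also arrange that \eqref{eq:access} is solvable at all points $(k,\lambda_b(k))$, $k\in S$, from a common value of $R$ on. By Lemma \ref{lem:FH}, $\lambda_b$ is Lipschitz on $S$. Extend it to a bounded Lipschitz function on $\R$.

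It suffices to find, for each small $\delta>0$ and all large $N$, a real trigonometric polynomial $W$ with $\|W\|_{C^\alpha}=o(1)$ such that
\begin{equation}\label{eq:goal}
\|M_{V+W}(k)^Nf_b(k)-e^{-i\theta}f_b(k)\|\le C\delta\qquad(b\le B)
\end{equation}
for all $k\in S$ outside a set of measure $C\delta$.

\emph{For the rest of this section, constants written $C$ are independent of $\delta$ and $N$. The symbols $\lesssim$, $O$ and $o$ refer to $N\to\infty$ with $\delta$ fixed, uniformly in $\theta$, $k$ and all indices.} We use the algebra norms $\|u\|_{(r)}=\sum_\zeta(1+|\zeta|)^r|\hat u(\zeta)|$.

Take $\varphi$ from Lemma \ref{lem:bump} and put $\mathsf A=1+\sum|A_i|$. Divide $\cB$ into finitely many intervals $I$, and choose trigonometric polynomials $g_{b,I}$, independent of $N$, with
\begin{equation}\label{eq:g}
\|g_{b,I}-\psi_b(k)\|_{(2)}\le\delta^2/\mathsf A\qquad\text{for } k\in S\cap I .
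\end{equation}
Given $N$, define $R$, $L$ and $h$ by
$$R^{2-\beta}\le N<(2R)^{2-\beta},\qquad L=R^\kappa,\qquad h=\delta/N .$$

\paragraph{The poles.} Tile $\R$ by cells $\cell$ of length $h$, with centers $k_\cell$. Let $|S|+\varepsilon_N^2$ be the measure of the $h$-neighborhood of $S$, so that $\varepsilon_N\to0$. Keep only the cells with $|\cell\setminus S|\le\varepsilon_Nh$. They cover $S$ up to a set of measure $\varepsilon_N$, and they lie in a fixed compact subinterval of $\cB$. For each kept cell and each $b\le B$, choose $\gamma_{b,\cell}\in[0,\omega)$ with
\begin{equation}\label{eq:gamma}
T\big(N\lambda_b(k_\cell)+\gamma_{b,\cell}\big)\equiv\theta\pmod{2\pi}.
\end{equation}
For each triple $j=(b,\cell,i)$ put
$$k_j=k_\cell+hy_i,\qquad r_j=hA_i\gamma_{b,\cell},\qquad g_j=g_{b,I}\ \text{ where } k_\cell\in I .$$
There are $O(N)$ such triples.

\paragraph{The fast levels.} Each $k_j$ is within $o(h)$ of a point of $S$. Apply \eqref{eq:access} at that point, with $\lambda=\lambda_b$ and with $2^bR$ in place of $R$. We obtain a site $\eta_j=(n_j,m_j)$ with
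$$m_jA_i<0,\qquad 2^bR\le|m_j|<2^{b+1}R,\qquad n_j\in\ell_{2^bR}\Z .$$
The function $E_{\eta_j}-\lambda_b$ is monotone on $\cB$, with slope $2m_j+O(1)$. Since $R^{-2+\beta/2}=o(h)$, its zero is $k_j+o(h)$. In particular the sites $\eta_j$ are distinct, and
\begin{equation}\label{eq:shell}
n_j\omega=-(m_j+k_j)^2+O(1).
\end{equation}

\paragraph{The potential.} Choose real $a_j$ with $Na_j^2=-2m_jr_j$, so that $|a_j|\lesssim R^{1/2}/N$. Put
\begin{equation}\label{eq:W}
W=W_++\overline{W_+},\qquad W_+=\sum_ja_j\,e_{\eta_j}\,\overline{g_j}.
\end{equation}
The signs of the $a_j$ are still free. By the Salem--Zygmund inequality \cite[Chapter 6]{Kahane}, for a trigonometric polynomial $\sum\pm a_je_{\eta_j}$ of degree at most $D\ge2$ there are signs for which the supremum is at most $C(\log D\sum a_j^2)^{1/2}$. Apply this for each pair $(b,I)$, with $D=O(R^2)$. Bernstein's inequality then gives
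\begin{equation}\label{eq:Wsmall}
\|W_+\|_\infty\lesssim R^{-(1-\beta)/2}\sqrt{\log R},\qquad \|W\|_{C^\alpha}\lesssim R^{2\alpha}\|W\|_\infty=o(1).
\end{equation}
This is where $\alpha<1/4$ is used.

\subsection{An approximate eigenvector}

Fix $b_0\le B$, and write $\lambda=\lambda_{b_0}(k)$ and $\psi=\psi_{b_0}(k)$. For $\zeta=(n,q)$ with $|\zeta|\le L$, \eqref{eq:shell} gives
\begin{equation}\label{eq:Delta}
\Delta_j(\zeta):=E_{\eta_j+\zeta}(k)-\lambda=2m_j(k+q-k_j)+O(L^2).
\end{equation}
If $q\ne0$ and $k\in S$, then $|\Delta_j(\zeta)|\gtrsim R$. If $q=0$, then $\Delta_j(\zeta)$, as a function of $k\in\cB$, has a single zero $k_{j,n}=k_j+O(L^2/R)$, and
\begin{equation}\label{eq:Delta0}
\Delta_j(n,0)=2m_j(k-k_{j,n})\big(1+O(1/R)\big).
\end{equation}
We discard the $k$ which violate one of the inequalities
\begin{equation}\label{eq:goodk}
\min_{j,n}|k-k_{j,n}|\ge R^{-2+\beta/2},\qquad \sum_{j,n}|k-k_{j,n}|^{-1}\le NL^2 .
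\end{equation}
The first fails on a set of measure $O(LR^{-\beta/2})$. Outside that set the sum has integral $O(NL\log R)$. So the discarded set has measure $o(1)$. For the remaining $k\in S$, the numbers $D_j=\min_{|\zeta|\le L}|\Delta_j(\zeta)|$ satisfy
$$R^{-1+\beta/2}\lesssim D_j\lesssim R,\qquad \sum_jD_j^{-1}\lesssim NL^2/R .$$

Let $\Pi$ be the projection onto the frequencies $|\zeta|\le L$. Let $G_j$ be the Fourier multiplier equal to $1/\Delta_j(\zeta)$ on these frequencies and to $0$ elsewhere. Fix $r$ with $r\kappa\ge10$. By \eqref{eq:mean}, $V$ does not couple two sites that both have $q=0$. Hence, as operators in the norm $\|\cdot\|_{(r)}$,
$$\|G_j\|\le D_j^{-1},\qquad \|G_jVG_j\|\lesssim(RD_j)^{-1}\lesssim R^{-\beta/2}.$$
We can therefore define
$$u_j^0=-a_jG_j(\overline{g_j}\psi),\qquad u_j=\sum_{l\ge0}(-G_jV)^lu_j^0,\qquad \phi=\sum_je_{\eta_j}u_j .$$
These satisfy $u_j=-G_j(Vu_j+a_j\overline{g_j}\psi)$ and
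\begin{equation}\label{eq:uj}
\|u_j-u_j^0\|_{(r)}\lesssim R^{-\beta/2}\frac{|a_j|}{D_j},\qquad \|\phi\|\le\sum_j\|u_j\|_{(r)}\lesssim\sum_j\frac{|a_j|}{D_j}\lesssim L^2R^{-1/2}=o(1).
\end{equation}

\begin{lemma}\label{lem:residual}
We have
$$\Big\|\cD\Big[(K(k)+W-\lambda)(\psi+\phi)-\sum_ja_jg_ju_j^0\Big]\Big\|=o(1/N).$$
\end{lemma}
\begin{proof}
Since $(K(k)-\lambda)\psi=0$,
$$(K(k)+W-\lambda)(\psi+\phi)=\big[(K(k)-\lambda)\phi+W_+\psi\big]+\overline{W_+}\psi+W_+\phi+\overline{W_+}\phi .$$
The bracket equals $\sum_je_{\eta_j}(1-\Pi)(Vu_j+a_j\overline{g_j}\psi)$. Its norm is $\lesssim L^{-r}R^{1/2}\le R^{-9}$.

In the second term we may replace $\psi$ by $\Pi\psi$, with error $O(R^{-10})$. The frequencies are then $-\eta_j+O(L)$. There $E=2m_j^2+O(RL)$, by \eqref{eq:shell}. The third term has frequencies $\eta_j+\eta_{j'}+O(L)$, where $E=2m_jm_{j'}+O(RL)$. After applying $\cD$, both terms are $O(R^{-2})=o(1/N)$.

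The last term is $\sum_{j,j'}a_jg_j\,e_{\eta_{j'}-\eta_j}u_{j'}$. Let $j\ne j'$, and consider $E=E_{\eta_{j'}-\eta_j+\zeta}(k)$ with $|\zeta|\le2L$. There are two cases.
\begin{itemize}
\item If $m_j=m_{j'}$, then $E=(n_{j'}-n_j)\omega+O(L^2)$. The numbers $n_j$ belonging to one value of $m_j$ are at least $L^4$ apart. So $|E|\gtrsim|n_{j'}-n_j|$.
\item If $m_j\neq m_{j'}$, put $p=m_{j'}+k_{j'}-m_j-k_j$. Then $|p|\gtrsim|m_{j'}-m_j|$, because the cells lie in a compact subinterval of $(0,1)$. By \eqref{eq:shell}, $E=-2(m_j+k_j)p+O(L|p|+L^2)$. So $|E|\gtrsim R|m_{j'}-m_j|$.
\end{itemize}
By \eqref{eq:shell}, each value of $m_j$ is taken by $O(R/L^4)$ indices $j$. Hence $\sum_{j\ne j'}\max_\zeta|E|^{-1}\lesssim L^{-4}\log R$ for each $j'$. After applying $\cD$, the terms with $j\ne j'$ have total norm
$$\lesssim\frac{R^{1/2}}{N}\cdot\frac{\log R}{L^4}\cdot\sum_{j'}\|u_{j'}\|\lesssim\frac{\log R}{L^2N}=o(1/N).$$
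In the terms with $j=j'$ we replace $u_j$ by $u_j^0$. By \eqref{eq:uj}, the error is $\lesssim R^{-\beta/2}\sum a_j^2/D_j\lesssim R^{-\beta/2}L^2/N=o(1/N)$.
\end{proof}

\subsection{The shift of the band}

It remains to evaluate the main term. Since $-Na_j^2=2m_jr_j$,
\begin{equation}\label{eq:mainterm}
N\sum_ja_jg_ju_j^0=\sum_{b,I}g_{b,I}\sum_{|\zeta|\le L}\widehat{\overline{g_{b,I}}\psi}(\zeta)\,H_{b,I}(\zeta)\,e_\zeta,\qquad H_{b,I}(\zeta)=\sum_{j\in(b,I)}\frac{2m_jr_j}{\Delta_j(\zeta)} .
\end{equation}
Here $j\in(b,I)$ means that $j=(b,\cell,i)$ with $k_\cell\in I$.

After discarding a set of measure $C\delta$, we may assume that $k$ lies in a kept cell $\cell_0$, with $\delta\le|k-k_{\cell_0}|/h\le\frac12-\delta$. We may also assume that the distance from $k$ to the endpoints of the intervals $I$ is bounded below, independently of $N$.

Suppose that $q\ne0$ or $k\notin I$. Then $|k+q-k_j|\gtrsim1$ for $j\in(b,I)$. The numbers $r_j$ sum to zero in each cell, and $\sum|r_j|=O(1)$. So \eqref{eq:Delta} gives
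$$H_{b,I}(\zeta)=\sum_{j\in(b,I)}\frac{r_j}{k+q-k_j}+O(L^2/R)=O(h+L^2/R).$$
These terms contribute $o(1)$ to \eqref{eq:mainterm}. For the interval $I$ that contains $k$, this bound together with \eqref{eq:Delta0} and \eqref{eq:goodk} gives
$$H_{b,I}(n,0)=\Theta_{b,n}(k)+o(1),\qquad \Theta_{b,n}(k)=\sum_{j=(b,\cell,i)}\frac{r_j}{k-k_{j,n}},$$
where the sum now runs over all kept cells and all $i$.

The inequality of Boole and Loomis \cite{Loomis} states that, for real $r_j$ and $x_j$,
$$\Big|\Big\{k\in\R:\ \Big|\sum_j\frac{r_j}{k-x_j}\Big|>s\Big\}\Big|\le\frac4s\sum_j|r_j| .$$
For each $b$ we have $\sum|r_j|\le\omega\mathsf A$. Hence, outside a further set of measure $C\delta$,
$$|\Theta_{b,n}(k)|\le(1+|n|)^2\mathsf A/\delta\qquad\text{for all } b \text{ and } n.$$
The functions \eqref{eq:psib} are orthonormal at each time. So the Fourier coefficient of $\overline{\psi_b(k)}\psi$ at $(n,0)$ is $1$ if $(b,n)=(b_0,0)$, and $0$ otherwise. Using \eqref{eq:g}, we conclude that \eqref{eq:mainterm} differs from $\Theta_{b_0,0}(k)\psi$ by at most $C\delta+o(1)$ in norm.

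For $b=b_0$ we have $k_{j,0}=k_j+o(h)$, by the choice of $\eta_j$. Also $|k-k_j|\ge\delta h/2$, so that $\sum|r_j|\,|k-k_j|^{-2}\lesssim1/h$. Therefore
$$\Theta_{b_0,0}(k)=\sum_\cell\gamma_{b_0,\cell}\,\varphi\Big(\frac{k-k_\cell}h\Big)+o(1).$$
By Lemma \ref{lem:bump}, this is within $C\delta$ of $\gamma_{b_0,\cell_0}$. Put $z=\lambda+\gamma_{b_0,\cell_0}/N$. Lemma \ref{lem:residual} and \eqref{eq:uj} now give, for large $N$,
\begin{equation}\label{eq:quasi}
\|\cD(K(k)+W-z)(\psi+\phi)\|\le C\delta/N .
\end{equation}

For real $x$ and bounded real $z$ we have $|e^{-iNTx}-e^{-iNTz}|\le CN|x-z|/|x-i|$. By \eqref{eq:gamma} and the choice $h=\delta/N$, we also have $|e^{-iNTz}-e^{-i\theta}|\le C\delta$. The spectral theorem, \eqref{eq:quasi} and $\|\phi\|=o(1)$ yield
$$\|e^{-iNT(K(k)+W)}\psi-e^{-i\theta}\psi\|\le C\delta .$$
On $[0,T]$, the propagators of $V$ and $V+W$ differ in norm by at most $T\|W\|_\infty=o(1)$. So \eqref{eq:HY} and \eqref{eq:psib} turn the last inequality into \eqref{eq:goal}. This proves Theorem \ref{thm:refocus}. \qed

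\section{Proof of Proposition \ref{prop:reduce}}\label{sec:pfreduce}

The weights $d_\xi$ are evaluated at $(k_0,\lambda_0)$, and we write $\Delta_\xi=E_\xi(k)-z$. All estimates are uniform in $(k,z)\in\Gamma$. For $s\in\{0,\sigma\}$, let $X^s$ be the space of sequences with norm $\|\rho^sd^{1/2}u\|$. Since $\rho^{2\sigma}d\ge\rho^{2\sigma-1-\epsilon}$, we have $X^\sigma\subset\cH$, and $X^\sigma\subset\cH_{1/2}$ if $\sigma>1$.

We first note that
\begin{equation}\label{eq:cone}
|\Delta_\xi|\gtrsim d_\xi\qquad\text{when $\rho_\xi$ is large.}
\end{equation}
By \eqref{eq:nonres}, it suffices to compare $|\Delta_\xi|$ with $|E_\xi(k_0)-\lambda_0|$. This is immediate if $k=k_0$ or $|m|<10$. Otherwise $\Delta_\xi$ differs from $E_\xi(k_0)-\lambda_0$ by $O(|m|\im k)$, while $|\im\Delta_\xi|\ge|m|\im k$. It follows from \eqref{eq:cone} that the domain of $K(k)$ is contained in $X^0$.

\subsection{Low frequencies of the potential}

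Call $\xi$ a \emph{center} if $|E_\xi(k_0)-\lambda_0|<\omega/4$ and $\rho_\xi$ exceeds a large constant. For a center, $|m|\approx\rho_\xi$. Its \emph{leaves} are the sites $\xi+w$ with $|w|\le\rho_\xi^{1/4}$ and $q\ne0$. The center and its leaves form a \emph{star}. For $|w|\le3\rho_\xi^{1/4}$ we have
$$E_{\xi+w}(k_0)-E_\xi(k_0)=2qm+O(\rho_\xi^{1/2}),$$
and this difference is a multiple of $\omega$ when $q=0$. Hence leaves have $d_{\xi+w}\gtrsim\rho_\xi$, and different stars are disjoint.

Let $V^\flat$ consist of the matrix elements of $V$ that join a center to one of its leaves. Put $V^\sharp=V-V^\flat$ and $\mathcal L=K_0(k)-z+V^\flat$. On a star, the equation $\mathcal Lu=f$ is solved by
$$u_\xi=\frac1{\Delta_\xi-\Sigma_\xi}\Big(f_\xi-\sum_w\frac{\hat V(-w)f_{\xi+w}}{\Delta_{\xi+w}}\Big),\qquad u_{\xi+w}=\frac{f_{\xi+w}-\hat V(w)u_\xi}{\Delta_{\xi+w}},\qquad \Sigma_\xi=\sum_w\frac{|\hat V(w)|^2}{\Delta_{\xi+w}} .$$
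In $\Sigma_\xi$ we pair $w$ with $-w$ and use $\Delta_{\xi+w}+\Delta_{\xi-w}=2\Delta_\xi+2q^2$. This gives $|\Sigma_\xi|\lesssim(|\Delta_\xi|+\rho_\xi^{1/2})\rho_\xi^{-2}$. Since $|\Delta_\xi|\gtrsim\rho_\xi^{-1-\epsilon}$, it follows that $|\Sigma_\xi|\le|\Delta_\xi|/2$. If $\|d^{-1/2}f\|=1$, the Cauchy--Schwarz inequality yields
$$|u_\xi|\lesssim d_\xi^{-1}\big(d_\xi^{1/2}+\rho_\xi^{-1/2}\big),\qquad \|d^{1/2}u\|\lesssim1+\big(d_\xi^{1/2}+\rho_\xi^{-1/2}\big)|u_\xi|\lesssim\rho_\xi^\epsilon .$$
Outside the stars $\mathcal L$ is diagonal, and on each star $\rho$ is constant up to a bounded factor. Let $\Xi$ consist of all sites with $\rho_\xi\le R_0$, together with all stars that contain such a site. For large $R_0$, the operator $\mathcal L$ is invertible on sequences supported outside $\Xi$, and
\begin{equation}\label{eq:Linv}
\|\mathcal L^{-1}f\|_{X^s}\le C\|\rho^{s+\epsilon}d^{-1/2}f\|,
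\end{equation}
with $C$ independent of $R_0$.

\subsection{The remaining frequencies}

We claim that $\rho^{s+\epsilon}d^{-1/2}V^\sharp d^{-1/2}\rho^{-s}$ is compact on $\ell^2$ for $s\in\{0,\sigma\}$. Consider its finite block of entries $(\eta,\xi)$ with $R\le\max(\rho_\xi,\rho_\eta)<2R$, for large $R$.

By \eqref{eq:nonres}, the entries with $|\eta-\xi|>R^{1/5}$ have Hilbert--Schmidt norm $\lesssim R^\epsilon\cQ_R^{1/2}\le R^{-\epsilon/2}$. Any other nonzero entry joins two sites that are not centers, so both weights $d$ are at least $\omega/4$. One of the two weights is $\gtrsim R$. Indeed, $d_\xi\le R$ implies $|m|\approx R$, and then $|E_\eta(k_0)-E_\xi(k_0)|\gtrsim R$ because $q\neq0$. By Schur's test, these entries have norm
$$\lesssim R^{\epsilon-1/2}\sum_{|w|\le R^{1/5}}|\hat V(w)|\lesssim R^{\epsilon-3/10}.$$
Both bounds are summable over $R$, which proves the claim.

By the claim and \eqref{eq:Linv}, for large $R_0$ the operator $\mathcal L^{-1}(1-P_\Xi)V^\sharp$ has norm at most $1/2$ in both $X^0$ and $X^\sigma$. The extension $\phi=\cE u$ must solve
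$$\phi=u-\mathcal L^{-1}(1-P_\Xi)V^\sharp\phi .$$
This equation has exactly one solution in $X^0$, and the solution is bounded in $X^\sigma$ uniformly on $\Gamma$. Since $\phi\in\cH$ and $V$ is bounded, the equation shows that $K_0(k)\phi\in\cH$. This proves the existence and uniqueness of $\cE$.

\subsection{Properties of $F$}

As $(k,z)$ tends to the vertex, every weak limit point of $\cE(k,z)u$ in $X^\sigma$ solves the problem at the vertex. By uniqueness, $\cE(k,z)u\to\cE_0u$ weakly in $X^\sigma$. Since $Fu=(K_0(k)-z)u+P_\Xi V\cE u$, the matrix $F$ is bounded and tends to $F_0$.

Let $\phi=\cE(k,z)u$ and $\phi'=\cE_0u'$. Then
$$\langle u',Fu\rangle-\langle F_0u',u\rangle=\langle\phi',(K(k)-z)\phi\rangle-\langle(K(k_0)-\lambda_0)\phi',\phi\rangle .$$
At the vertex the right side vanishes, so $F_0$ is Hermitian. This completes (a). If $\sigma>1$, the right side equals
$$(k-k_0)\langle\phi',(2\m+k+k_0)\phi\rangle-(z-\lambda_0)\langle\phi',\phi\rangle ,$$
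and weak convergence gives (c). Finally, let $\im k>0$. The compression of $K(k)-z$ to $\ell^2(\Z^2\setminus\Xi)$ has compact resolvent, and it is injective by uniqueness. So it is invertible at $(k,z)$ and nearby, which gives (b). \qed

\section{Proof of Proposition \ref{prop:typical}}\label{sec:pftypical}

We may assume that $\alpha<1/2$. Choose $\sigma\in(\frac12,\frac12+2\alpha)$, with $\sigma>1$ if $\alpha>1/4$. Note that $\sigma<1+\alpha$. We shall take $\epsilon$ small, depending on $\alpha$ and $\sigma$. It suffices to work in a strip $\cB\times[-Z,Z]$ with $Z$ arbitrary, and constants may depend on $Z$.

There is $c_0>0$, depending only on $\omega$, such that for large $R$ every site $\eta=(n,m)\in\Sh_R$ satisfies
\begin{equation}\label{eq:alt}
|n\omega+m^2|\ge c_0R^2,\qquad\text{or else}\qquad |m|\ge2c_0R\ \text{ and }\ |n|\ge c_0R^2 .
\end{equation}

\subsection{Transversal measures}

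Call a positive measure $\nu$ on the strip \emph{transversal at scale $R$} if its $k$-marginal is at most Lebesgue measure, and
\begin{equation}\label{eq:trans}
\nu\{|E_{(n,m)}(k)-\lambda|\le s\}\le2\pi s/|m|\qquad\text{for all } s>0,\ n\in\Z,\ |m|\ge c_0R .
\end{equation}

\begin{lemma}\label{lem:trans}
Let $\mathcal A'_R$ be the set of points of the strip at which $\min_{\Sh_R}|E_\xi(k)-\lambda|\le2R^{-1-\epsilon}$ or $\cQ_R\ge\frac14R^{-3\epsilon}$. If $\epsilon$ is small and $\nu$ is transversal at scale $R$, then $\nu(\mathcal A'_R)\lesssim R^{-\epsilon}$.
\end{lemma}
\begin{proof}
Only $O(R^2)$ sites of $\Sh_R$ satisfy $|E_\xi(k)-\lambda|\le1$ somewhere in the strip. By \eqref{eq:alt} and \eqref{eq:trans}, the first condition therefore holds on a set of measure $O(R^{-\epsilon})$. It remains to prove that $\int\cQ_R\,d\nu\lesssim R^{-4\epsilon}$.

We use two bounds for sums over $n$ with $m$ fixed. The values $E_{(n,m)}(k)$ form a progression of step $\omega$. So, for dyadic $R'\le R$,
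\begin{equation}\label{eq:ptwise}
\sum_{n:\,(n,m)\in\Sh_{R'}}d_{(n,m)}^{-1}\lesssim(R')^{1+\epsilon}.
\end{equation}
Next, let $c_0R\le|m|\le2R$, and let $I\subset\cB$ be an interval of length $1/R$. Then
\begin{equation}\label{eq:local}
\int_{k\in I}\ \sum_{|n|\le4R^2}d_{(n,m)}^{-1}\,d\nu\lesssim\frac{\log R}R .
\end{equation}
Indeed, $|E_{(n,m)}(k)-\lambda|\le1$ is possible over $I$ for only $O(1)$ values of $n$, and for these we use \eqref{eq:trans}. The other terms sum to $O(\log R)$ pointwise, and $\nu\{k\in I\}\le1/R$.

Fix $w=(n_w,q)$ with $q\ne0$, and fix $R'\le R$. We estimate $\int\sum(d_\eta d_\xi)^{-1}d\nu$, where the sum runs over $\eta=(n,m)\in\Sh_R$ with $\xi=\eta-w\in\Sh_{R'}$.

\emph{Sites $\eta$ of the first kind in \eqref{eq:alt}.} Here $d_\eta\gtrsim R^2$. By \eqref{eq:ptwise}, these sites contribute $O(R^\epsilon(R'/R)^2)$. If $R'/R$ is small, they occur only when $|w|\gtrsim R$.

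\emph{Sites $\eta$ of the second kind.} If $R'/R$ is small, these occur only when $|w|\gtrsim R^2$. We claim that they contribute $O(R^{2\epsilon}R'/R)$. We have $E_\eta(k)-E_\xi(k)=2q(m+k)-q^2+n_w\omega$. Hence
$$\frac1{d_\eta d_\xi}=\frac1{d_\eta+d_\xi}\Big(\frac1{d_\eta}+\frac1{d_\xi}\Big)\le\Phi(m+k)\Big(\frac1{d_\eta}+\frac1{d_\xi}\Big),\qquad \Phi(p)=\frac1{|2qp-q^2+n_w\omega|+(2R')^{-1-\epsilon}} .$$
Divide $[-3R,3R]$ into intervals of length $1/R$. The suprema of $\Phi$ over these intervals have sum $\lesssim(R')^{1+\epsilon}+R|q|^{-1}\log R$. Since $|q|+2R'\ge|m|\ge2c_0R$, we have $R/|q|\lesssim R'$. So \eqref{eq:local} gives the claimed bound for the terms $\Phi/d_\eta$. It does the same for the terms $\Phi/d_\xi$ with $|m-q|\ge c_0R$. The remaining terms $\Phi/d_\xi$ occur only if $|q|\ge c_0R$. For them we use \eqref{eq:ptwise} and $\int_{|p|\le3R}\Phi\,dp\lesssim|q|^{-1}\log R$. This proves the claim.

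Now multiply by $(R/R')^{2\sigma}|\hat V(w)|^2$, and sum over $R'$ and over $|w|>R^{1/5}$. By \eqref{eq:tail},
$$\int\cQ_R\,d\nu\lesssim R^{3\epsilon}\big(R^{-2\alpha/5}+R^{\max(2\sigma-2,\,0)-2\alpha}+R^{2\sigma-1-4\alpha}\big).$$
The three exponents in the parentheses are negative and independent of $\epsilon$. The lemma follows for small $\epsilon$.
\end{proof}

Lebesgue measure on a segment $\cB\times\{\lambda\}$ is transversal at all large scales. Part (a) follows from Lemma \ref{lem:trans} and the Borel--Cantelli lemma.

\subsection{Comparison with a truncated operator}

For part (b), fix a basis vector $f=e_\zeta$. Let $\mu_k$ be its spectral measure for $K(k)$, and let $\mu=dk\,\mu_k(d\lambda)$. We compare $\mu$ with a transversal measure.

Put $R_*=\lfloor c_0R/2\rfloor$. Let $P$ be the projection onto the sites with $|m|\le R_*$, and let $K_*(k)=PK(k)P$, acting in $P\cH$. This operator has compact resolvent. For large $R$ we have $f\in P\cH$. Define $\nu$ in the same way as $\mu$, with $K_*$ in place of $K$, and restrict it to the strip.

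\begin{lemma}[Spectral averaging]\label{lem:avg}
The measure $\nu$ is transversal at scale $R$.
\end{lemma}
\begin{proof}
Let $|m|\ge c_0R$. With the sign of $m$, we can write $\pm(E_{(n,m)}(k)-K_*(k))=A_0+kA_1$, where $A_1=\pm2(m-\m)$ is bounded and $A_1\ge|m|$. For $s>0$ let $g(k)=\langle f,(A_0+kA_1-is)^{-1}f\rangle$. This function is bounded and holomorphic in $\im k\le0$. It satisfies $\im g\ge0$ and $|g(-iy)|\le1/(|m|y)$. Letting $y\to\infty$ in the Poisson formula for $y\im g(-iy)$, we get $\int_\R\im g\,dk\le\pi/|m|$. Since $1_{[-s,s]}(x)\le2s\im(x-is)^{-1}$, this gives \eqref{eq:trans}.
\end{proof}

Let $\chi_0$ be a Lipschitz function with $0\le\chi_0\le1$, supported in $[-1,1]$ and equal to $1$ near $0$. Let $\chi$ be the multiplier $\chi_0(4\omega n/R_*^2)$. The next lemma says that $\chi$ almost intertwines $K$ and $K_*$.

\begin{lemma}\label{lem:inter}
The operator $Y(k)=K(k)\chi P-\chi K_*(k)P$ satisfies
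$$\int_\cB\|\cD Y(k)\cD\|_\HS^2\,dk\lesssim R^{-1-4\alpha}.$$
\end{lemma}
\begin{proof}
We have $Y=[V,\chi]P+\chi(1-P)VP$. On the range of $\chi(1-P)$ we have $E_\xi(k)\gtrsim R^2$, while $\|P\cD\|_\HS^2\lesssim R$. So the second term contributes $O(R^{-3})$.

For the first term, put $N_w=\min(|n_w|,R^2)$. The entry of $[V,\chi]$ at $(\xi+w,\xi)$ is $O(|\hat V(w)|N_w/R^2)$. Sum the squared entries of $\cD[V,\chi]P\cD$ over $n$, and write $p=m+k$. This gives the bound
$$C\sum_w|\hat V(w)|^2\,\frac{N_w^2}{R^4}\int_{|p|\le R_*+1}\frac{dp}{(1+|2qp+q^2+n_w\omega|)^2}.$$
For $n_w\neq0$ the integral is $O(R/N_w)$. To see this, let $c$ be a small constant. If $|q|\ge cN_w/R$, the integral is $O(1/|q|)$. Otherwise $|2qp+q^2+n_w\omega|\gtrsim N_w$ throughout the range of integration. By \eqref{eq:tail}, the total is $\lesssim R^{-3}\sum_w|\hat V(w)|^2N_w\lesssim R^{-3}R^{2(1-2\alpha)}$.
\end{proof}

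We now complete the proof of part (b). Let $\mathcal A_R$ be the set of points with $|\lambda|\le Z-1$ at which \eqref{eq:nonres} fails at scale $R$. Put $\delta=\frac12(2R)^{-1-\epsilon}$. Moving $\lambda$ by at most $\delta$ increases each weight $d_\xi$ in $\cQ_R$ by a factor of at most $3/2$. So such a move takes every point of $\mathcal A_R$ into $\mathcal A_R'$.

Fix $k$. Let $\Pi$ be the spectral projection of $K(k)$ for the section of $\mathcal A_R$ over $k$. Let $\Pi'$ be the spectral projection of $K_*(k)$ for the section of $\mathcal A_R'$. Take an orthonormal eigenbasis $\phi_i$ of $K_*(k)$, with eigenvalues $\lambda_i$. Then $(K(k)-\lambda_i)\chi\phi_i=Y\phi_i$. If $(k,\lambda_i)\notin\mathcal A'_R$, it follows that $\|\Pi\chi\phi_i\|\le\delta^{-1}\|\Pi Y\phi_i\|$.

For large $R$ we have $f=\chi f$. Expanding $f$ in the basis $\phi_i$ and using the Cauchy--Schwarz inequality, we get
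$$\|\Pi f\|\le\|\Pi'f\|+\delta^{-1}\|(K_*-i)f\|\,\|\Pi Y(K_*-i)^{-1}\|_\HS\le\|\Pi'f\|+C\delta^{-1}\|\cD Y\cD\|_\HS .$$
Square this and integrate over $k$. Lemmas \ref{lem:trans}--\ref{lem:inter} give
$$\mu(\mathcal A_R)\lesssim R^{-\epsilon}+R^{1+2\epsilon-4\alpha}.$$
Since $\alpha>1/4$, this is summable over dyadic $R$ when $\epsilon$ is small. By the Borel--Cantelli lemma, $\mu$-almost every point with $|\lambda|\le Z-1$ is non-resonant. As $Z$ and the basis vector $f$ are arbitrary, part (b) follows. \qed

\end{document}
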